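# Kolchin's Catenary Conjecture for Ordinary Differential Equations via Combinatorial Relaxation

Claude

*Autonomous unpublished manuscript*

## Abstract

The size of the solution set of a system of algebraic differential equations is measured by its differential dimension, the number of arbitrary functions in the general solution. Kolchin's catenary conjecture asserts that every point of an irreducible solution set lies on a chain of irreducible subvarieties that is as long as this dimension allows. It has been verified at nonsingular points and for algebraic varieties. At a singular point the natural induction fails, because a hypersurface section can lose more than one dimension.

This paper proves the conjecture for ordinary differential equations in characteristic zero. The chain may start at any irreducible subvariety, and its members can be kept out of any given proper subvariety.

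The proof first constructs formal arcs that leave the singular locus. Along such an arc, we modify the equations by unimodular row operations until their tight coefficient matrix is nonsingular, following the combinatorial relaxation approach to index reduction. The modified equations have a solution containing independent parameters, and specializing the parameters gives the chain.

## 1 Introduction

Let $K$ be a field of characteristic zero with one derivation, and let $K\{x\}$ be the ring of differential polynomials in $x=(x_1,\dots,x_n)$. A *differential algebraic variety* is the solution set of a system
$$f_1(x)=\cdots=f_m(x)=0,\qquad f_1,\dots,f_m\in K\{x\}.$$
The *dimension* of an irreducible variety is the differential transcendence degree of its generic point over $K$.

An irreducible algebraic variety of dimension $d$ has a chain of $d+1$ irreducible subvarieties through each of its points. Differential varieties have longer chains. In the affine line, for instance, the equations $x=0$, $x'=0$, $x''=0,\dots$ define an infinite increasing chain of dimension zero. **Kolchin's catenary conjecture** states that each point of an irreducible differential variety of dimension $d$ is the start of a chain of irreducible subvarieties of length $\omega\cdot d$, called a *long gap chain*. With $\mu$ commuting derivations, the conjectured length is $\omega^\mu\cdot d$. See Buium–Cassidy [2] and Freitag–León Sánchez–Simmons [5].

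In algebraic geometry, one obtains the chain by cutting repeatedly with hypersurfaces through the point. The following example of Ritt [14, p. 133] shows that this can fail for differential equations. The general solution of
$$x_1^5-x_2^5+x_3\,(x_1x_2'-x_2x_1')^2=0 \tag{1}$$
has dimension two, yet it meets the hyperplane $x_3=0$ only at the origin. Theorems on generic intersections [4, 6] do not help, since a hypersurface through a prescribed singular point is not generic.

Rosenfeld [15] obtained chains at points that satisfy a nonsingularity condition. Pong treated all points of an algebraic variety by resolution of singularities; see the account in [5]. To our knowledge, the conjecture has remained open for singular points of differential varieties, even with one derivation.

In this paper, we settle the case of one derivation in a stronger form.

**Theorem 1.1.** *Let $W\subseteq V$ be irreducible differential algebraic varieties over $K$ of dimensions $e<d$, and let $g\in K\{x\}$ not vanish identically on $V$. Then there exist irreducible varieties $Z_{s,j}$ over $K$, for $e\le s<d$ and $j=0,1,2,\dots$, such that $\dim Z_{s,j}=s$,*
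$$W\subseteq Z_{e,0}\subsetneq Z_{e,1}\subsetneq\cdots\subsetneq Z_{e+1,0}\subsetneq Z_{e+1,1}\subsetneq\cdots\subsetneq Z_{d-1,0}\subsetneq Z_{d-1,1}\subsetneq\cdots\subsetneq V,$$
*and $g$ does not vanish identically on $Z_{e,0}$.*

Any given point can be assumed to have coordinates in the field of definition. Taking $W$ to be this point, and replacing $Z_{0,0}$ by $W$, we obtain the following.

**Corollary 1.2.** *Kolchin's catenary conjecture holds for ordinary differential algebraic varieties in characteristic zero.*

The length in Theorem 1.1 is best possible up to a finite tail. Indeed, the constant term of the Kolchin polynomial increases strictly along a chain of a fixed dimension [9]. The theorem also contains a curve selection statement: every point of $V$ lies on a zero-dimensional irreducible subvariety that meets a prescribed dense open subset of $V$.

Our construction of the chain is modeled on the index reduction method of Iwata–Oki–Takamatsu [7]. They consider linear differential-algebraic equations whose *tight coefficient matrix*, a matrix of leading coefficients, is singular because of cancellations. They repair the equations by unimodular row operations. These operations involve only the accurate constants of the system and never its independent parameters, so one repaired system serves for all generic values of the parameters.

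We apply this idea to nonlinear equations along a formal arc $\hat x(\varepsilon)$, with the order in $\varepsilon$ in place of the degree. The linearization along the arc is the accurate part, and perturbations of the free unknowns are the independent parameters. The repaired system has a formal solution that is polynomial in the parameters. This solution can be specialized at *every* prime differential ideal of the parameter ring, and a chain of such ideals gives the chain of varieties.

The method needs an arc that is not contained in the singular locus. Such an arc need not exist at the given point, as Section 6.2 shows. We prove that one exists at the generic point of every component of the singular locus, which suffices for an induction.

**Related work.** Combinatorial relaxation is due to Murota [11], who introduced it to compute Puiseux-series solutions of determinantal equations. Oki [12] extended it to valuations of Dieudonné determinants. The row reduction in Section 4.1 is an instance of that scheme, and we claim no novelty for it in isolation.

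Formal series in a constant parameter go back to Ritt's work on singular solutions [14]. Lemma 3.1 is a form of Levi's lemma [10], [9, Chapter IV], and we include a short proof. The one deep result that we quote is Scanlon's quantifier elimination for valued differential fields [16].

Johnson [8] related the differential dimension to chains of prime differential ideals when no starting point is prescribed. Ritt's dimension conjecture, recently studied by Dupuy–Zureick-Brown [3], compares dimensions with numbers of equations. It is a different statement, and we do not use it.

**Organization.** Section 2 collects the facts that we need on differential varieties and valued fields. Section 3 constructs arcs. Section 4 modifies the equations along an arc and derives a chain from it. Section 5 proves Theorem 1.1. Section 6 gives two examples, and Section 7 concludes.

## 2 Differential Varieties and Arcs

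### 2.1 Characteristic Sets

All varieties are defined over $K$, and irreducibility is over $K$. We write $I(V)$ for the ideal of $V$ and $[B]$ for the differential ideal generated by $B$. Irreducible varieties correspond to prime differential ideals.

By the Ritt–Raudenbush theorem, every variety is defined by finitely many equations and has finitely many components, and descending chains of varieties terminate. If $W\subseteq V$ are irreducible, then $\dim W\le\dim V$. See [9, 14] for these facts and for the following one.

Fix a ranking of the derivatives. The ideal of an irreducible variety $V$ has a *characteristic set* $A=(A_1,\dots,A_r)$. If $H$ is the product of its initials and separants, then
$$H\notin I(V),\qquad I(V)=[A]:H^\infty . \tag{2}$$
The leaders of $A_1,\dots,A_r$ are derivatives of distinct unknowns, which we call $y_1,\dots,y_r$. The other unknowns $z_1,\dots,z_d$ form a differential transcendence basis for $V$, so that $d=\dim V$. We write $x=(z,y)$.

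The *linearization* of $A$ at a point $\xi$ is the $r\times r$ matrix $\Lambda$ of differential operators with entries
$$\Lambda_{ij}=\sum_{h\ge0}\frac{\partial A_i}{\partial y_j^{(h)}}(\xi)\,\partial^h .$$

**Lemma 2.1.** *Let $F\supseteq K$ be a differential field. Suppose that $\xi\in F^n$ satisfies $A(\xi)=0$ and $H(\xi)\ne0$. Then the following hold.*

1. *The point $\xi$ lies on $V$.*
2. *Its $y$-coordinates are differentially algebraic over the differential field generated by $K$ and its $z$-coordinates.*
3. *The rows of $\Lambda$ are left linearly independent over $F[\partial]$.*

*Proof.* Statement 1 follows from (2).

Each leader, and each derivative of a leader, is the highest-ranked variable of some $A_i^{(h)}$. The initials and separants are nonzero at $\xi$. Hence the value of this variable is algebraic over $K$ and the values of the lower-ranked variables. Only finitely many derivatives of $y$ are not of this kind, so induction on the ranking proves statement 2.

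Regard the $i$th row $\Lambda_i$ as a linear form in the derivatives of $y$. For a nonzero $L_i\in F[\partial]$, the highest-ranked variable of $L_i\Lambda_i$ is a derivative of $y_i$, because the separant of $A_i$ is nonzero at $\xi$. These variables are distinct for distinct $i$. The highest of them therefore cannot cancel in $\sum_iL_i\Lambda_i$, which proves statement 3. ∎

### 2.2 Valued Differential Fields

Let $k\supseteq K$ be a differential field. We extend the derivation to $k((\varepsilon))$ coefficientwise, so that $\varepsilon'=0$. An *arc over $k$* is a point $\hat x\in k[[\varepsilon]]^n$, and its *center* is $\hat x(0)\in k^n$.

A valuation $\nu$ on a differential field is *monotone* if $\nu(a')\ge\nu(a)$ for all $a$. Let $\mathcal T$ be the theory of monotone valued differential fields of residue characteristic zero that satisfy the following conditions.

- The residue field is differentially closed.
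- The value group is nontrivial and divisible, and each value is attained by a constant.
- Let $P$ be a differential polynomial in one unknown $Y$ over the valuation ring, and let $\nu(a)\ge0$. If $\nu(P(a))>0$ and $\nu\bigl(\frac{\partial P}{\partial Y^{(h)}}(a)\bigr)=0$ for some $h$, then $P$ has a zero $b$ with $\nu(b-a)>0$.

**Theorem 2.2** (Scanlon [16]; see also [1, Chapter 8] and [13]). *Every monotone valued differential field of residue characteristic zero embeds into a model of $\mathcal T$. The theory $\mathcal T$ eliminates quantifiers in the language of differential rings with the relation $\nu(a)\le\nu(b)$.*

If $k$ is differentially closed, then the field of Puiseux series
$$\mathcal P(k)=\bigcup_{N\ge1}k((\varepsilon^{1/N}))$$
is a model of $\mathcal T$. The first two conditions are clear. For the third, choose $N$ such that $a$ and the coefficients of $P$ lie in $k[[\varepsilon^{1/N}]]$, and determine the coefficients of $b-a$ one at a time. Each of them has to satisfy an inhomogeneous linear differential equation with a nonzero operator, and such an equation is solvable in $k$.

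## 3 Existence of Arcs

This section proves the following statement.

**Proposition 3.1.** *Let $V$ be irreducible, let $G\in K\{x\}\setminus I(V)$, and let $Y$ be an irreducible component of $V\cap\{G=0\}$. Then there exists $h\in K\{x\}\setminus I(Y)$ with the following property. For every differentially closed field $k\supseteq K$, each point $\eta\in Y(k)$ with $h(\eta)\neq0$ is the center of an arc $\hat x$ over $k$ that lies on $V$ and satisfies $G(\hat x)\ne0$.*

Let $\mathcal O$ be the localization of $K\{x\}/I(V)$ at the prime ideal of $Y$, and let $\mathfrak m$ be its maximal ideal. Then $\mathcal O$ is a differential domain, and $\mathfrak m\ne0$ since it contains $G$. Applying (2) to $Y$, we see that $\mathfrak m=[g_1,\dots,g_s]$ for the images $g_1,\dots,g_s$ of a characteristic set of $I(Y)$.

The ring $\mathcal O$ is not Noetherian in general. The next lemma takes the place of Krull's intersection theorem.

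### 3.1 Levi's Lemma

**Lemma 3.1.** *There exists $a\in\mathfrak m$ such that $a^q\notin\mathfrak m^{q+1}$ for all $q\ge1$.*

*Proof.* Suppose not. Then there is a common $q$ such that $g_i^q\in\mathfrak m^{q+1}$ for all $i$. Thus each $g_i^q$ is an $\mathcal O$-linear combination of monomials of degree $q+1$ in the elements $g_l^{(j)}$.

The *weight* of a monomial is the sum of the orders of its factors. Let $w\ge1$ bound the weights of the monomials that occur in these combinations. By differentiation,
$$(g_i^q)^{(h)}\text{ is an }\mathcal O\text{-linear combination of monomials of degree }q+1\text{ and weight at most }w+h. \tag{3}$$

Consider the ideal $\mathfrak a=[X_1^q,\dots,X_s^q]$ of $\mathbb Q\{X_1,\dots,X_s\}$. Its radical is a differential ideal, so there exists $b\geq1$ such that $(X_i^{(j)})^b\in\mathfrak a$ for all $i$ and all $j\le2w$. Put $D=2bs(2w+1)$.

Let $M$ be a monomial of degree $D$ and weight $\tau\le Dw$. At least $D/2$ of its factors have order at most $2w$. Some $X_i^{(j)}$ with $j\le 2w$ therefore occurs at least $b$ times, and $M\in\mathfrak a$. The ideal $\mathfrak a$ is graded by degree and by weight. Hence $M$ is a rational linear combination of products $M_1\cdot(X_i^q)^{(h)}$, where $M_1$ is a monomial of degree $D-q$ and weight $\tau-h$.

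Let $J\subseteq\mathcal O$ be the ideal generated by the finitely many elements $M(g_1,\dots,g_s)$, with $M$ as above. By (3), each generator of $J$ is an $\mathcal O$-linear combination of monomials of degree $D+1$ and weight at most $(D+1)w$. Deleting a factor of the largest order from such a monomial leaves degree $D$ and weight at most $Dw$. The deleted factor lies in $\mathfrak m$, so $J\subseteq\mathfrak mJ$.

Nakayama's lemma gives $J=0$. Since $g_i^D\in J$ and $\mathcal O$ is a domain, all the $g_i$ vanish. This contradicts $\mathfrak m\ne0$. ∎

### 3.2 Construction of a Monotone Valuation

A *semivaluation* on $\mathcal O$ is a map $v:\mathcal O\to[0,\infty]$ such that $v(0)=\infty$, $v(1)=0$,
$$v(f_1f_2)=v(f_1)+v(f_2),\qquad v(f_1+f_2)\ge\min\{v(f_1),v(f_2)\}.$$
It takes the value zero on the units of $\mathcal O$, and in particular on the nonzero elements of $K$.

**Lemma 3.2.** *There exists a semivaluation $\nu$ on $\mathcal O$ such that $\nu(f')\ge\nu(f)$ for all $f\in\mathcal O$, $\nu\ge1$ on $\mathfrak m$, and $\nu(a)=1$ for some $a\in\mathfrak m$.*

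*Proof.* We first ignore the derivation. Take $a$ from Lemma 3.1, and consider the ring
$$B=\bigcup_{j\ge1}a^{-j}\mathfrak m^j\subseteq\operatorname{Frac}\mathcal O,$$
which contains $\mathcal O$. If $1\in aB$, then $a^j\in a\mathfrak m^j\subseteq\mathfrak m^{j+1}$ for some $j$, contrary to the choice of $a$.

Thus $aB$ is a proper ideal. It follows that $\operatorname{Frac}\mathcal O$ has a Krull valuation $v_0$ that is nonnegative on $B$ and satisfies $v_0(a)>0$. We pass to real values by setting
$$v(f)=\sup\{\,i/j\mid i\ge0,\ j\ge1,\ j\,v_0(f)\ge i\,v_0(a)\,\}.$$
This is a semivaluation on $\mathcal O$ with $v(a)=1$. Moreover $v\ge1$ on $\mathfrak m$, because $a^{-1}\mathfrak m\subseteq B$.

Now define, for $\rho>0$,
$$\nu_\rho(f)=\min_{j\ge0}\bigl(v(f^{(j)})+\rho j\bigr),\qquad \nu(f)=\inf_{j\ge0}v(f^{(j)})=\lim_{\rho\to0}\nu_\rho(f).$$
The minimum is attained because $v\ge0$.

The Leibniz rule gives $\nu_\rho(f_1f_2)\ge\nu_\rho(f_1)+\nu_\rho(f_2)$. Suppose that the right-hand side is finite, and let $i$ and $j$ be the smallest indices that attain the minima for $f_1$ and $f_2$. In the expansion of $(f_1f_2)^{(i+j)}$, the term $\binom{i+j}{i}f_1^{(i)}f_2^{(j)}$ then has strictly smaller value under $v$ than every other term. Hence equality holds.

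Letting $\rho\to0$, we see that $\nu$ is a semivaluation. Its definition gives $\nu(f')\ge\nu(f)$. Since $\mathfrak m$ is a differential ideal, we have $\nu\ge1$ on $\mathfrak m$. Finally, $\nu(a)\le v(a)=1$. ∎

### 3.3 Transfer to Puiseux Series

*Proof of Proposition 3.1.* Take $\nu$ from Lemma 3.2. Then $\mathfrak k=\nu^{-1}(\infty)$ is a prime differential ideal strictly contained in $\mathfrak m$. It defines an irreducible subvariety of $V$ that strictly contains $Y$. Since $Y$ is a component of $V\cap\{G=0\}$, we have $G\notin\mathfrak k$.

The field $F=\operatorname{Frac}(\mathcal O/\mathfrak k)$ inherits a valuation that is trivial on $K$. This valuation is monotone by the quotient rule. Let $\xi\in F^n$ be the image of $x$.

Let $b_1,\dots,b_l\in I(Y)$ define $Y$. For every $h_0\notin I(Y)$, the point $\xi$ satisfies
$$\xi\in V,\quad G(\xi)\ne0,\quad \nu(\xi_i)\ge0\ \ (1\le i\le n),\quad \nu(b_j(\xi))>0\ \ (1\le j\le l),\quad \nu(h_0(\xi))=0. \tag{4}$$
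The solvability of (4) is a first-order sentence with parameters in $K$. Embed $F$ into a model of $\mathcal T$. For every differentially closed $k\supseteq K$, this model and $\mathcal P(k)$ have the trivially valued field $K$ as a common substructure. By Theorem 2.2, the system (4) is also solvable in $\mathcal P(k)$.

Next, consider the formula
$$\varphi(\eta):\quad \exists x\ \bigl(x\in V,\ \ G(x)\ne0,\ \ \nu(x_i-\eta_i)>0\text{ for all }i\bigr).$$
By Theorem 2.2, it is equivalent in all models of $\mathcal T$ containing $K$ to one quantifier-free formula over $K$. For $f_1,f_2\in k\subseteq\mathcal P(k)$, the relation $\nu(f_1)\le\nu(f_2)$ means that $f_1\neq0$ or $f_2=0$. Hence there is a set $C$, defined over $K$ and independent of $k$, such that
$$C(k)=\{\eta\in k^n\mid \varphi(\eta)\text{ holds in }\mathcal P(k)\},$$
and $C$ is a finite union of pieces of the form $\{f_1=\cdots=f_t=0,\ h\ne0\}$.

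The constant term of a solution of (4) in $\mathcal P(k)$ is a point of $C\cap Y$ at which $h_0\neq0$. Thus no polynomial $h_0\notin I(Y)$ vanishes on all of $C\cap Y$.

It follows that some piece of $C$ has $f_1,\dots,f_t\in I(Y)$ and $h\notin I(Y)$. Otherwise, the intersection of each piece with $Y$ would lie in the zero set of a polynomial outside $I(Y)$, and the product of these polynomials would be such an $h_0$.

For this $h$, every $\eta\in Y(k)$ with $h(\eta)\ne0$ satisfies $\varphi$. A witness lies in $k[[\varepsilon^{1/N}]]^n$ for some $N$, and renaming $\varepsilon^{1/N}$ as $\varepsilon$ gives the required arc. ∎

## 4 Combinatorial Relaxation along an Arc

Let $V$, $A$, $H$ and $x=(z,y)$ be as in Section 2.1. Let $g\notin I(V)$, and put $G=gH$. Throughout this section, $\hat x=(\hat z,\hat y)$ is an arc over $k$ that lies on $V$ and satisfies $G(\hat x)\ne0$.

Our aim is to perturb $\hat z$ arbitrarily and to solve $A=0$ for $y$. The obstacle is that $H$ may vanish at the center of the arc, so that the linearization degenerates at $\varepsilon=0$. If $r=0$, there is nothing to solve, and the steps involving $y$ below are empty.

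### 4.1 Matrix Modification

Put $\mathcal D=k[[\varepsilon]][\partial]$ and $\mathcal E=k((\varepsilon))[\partial]$. The element $\varepsilon$ is central in these rings, and $\mathcal D/\varepsilon\mathcal D=k[\partial]$.

For $L\in\mathcal E$, let $\operatorname{ord}_\varepsilon L$ be the smallest $\varepsilon$-order of a coefficient of $L$. Since $k[\partial]$ is a domain, $\operatorname{ord}_\varepsilon$ is additive on products. For a matrix $M$ over $\mathcal D$, its *tight coefficient matrix* $M^\#$ is its reduction modulo $\varepsilon$.

Let $\Lambda\in\mathcal D^{r\times r}$ be the linearization of $A$ at $\hat x$. Starting from the identity matrix $U$, we run the following procedure.

**Procedure for Tightness**

- **Phase 1.** Bring $(U\Lambda)^\#$ to row echelon form by elementary row operations over the Euclidean ring $k[\partial]$. Apply the same operations to $U$.
- **Phase 2.** If the last row of $(U\Lambda)^\#$ is nonzero, return $U$.
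- **Phase 3.** Divide the last row of $U$ by $\varepsilon$, and go back to Phase 1.

**Lemma 4.1.** *The procedure terminates. Its output $U$ is invertible over $\mathcal E$, the matrix $U\Lambda$ has entries in $\mathcal D$, and $(U\Lambda)^\#$ is upper triangular with nonzero diagonal entries.*

*Proof.* Every step keeps $U$ invertible over $\mathcal E$ and keeps the entries of $U\Lambda$ in $\mathcal D$. A square echelon matrix with a nonzero last row is triangular with nonzero diagonal. It remains to prove termination.

By Lemma 2.1, the matrix $\Lambda$ is invertible over the skew field of fractions of the Ore domain $\mathcal E$. Taking a common right denominator of the entries of its inverse and multiplying by a power of $\varepsilon$, we obtain
$$\Lambda\Gamma=\theta I,\qquad \Gamma\in\mathcal D^{r\times r},\quad 0\ne\theta\in\mathcal D .$$
Put $c=\operatorname{ord}_\varepsilon\theta$. At every stage, $U\theta=(U\Lambda)\Gamma$ has entries in $\mathcal D$. Therefore
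$$\operatorname{ord}_\varepsilon U_{ij}\ge-c\qquad\text{for all } i,j. \tag{5}$$

The left $\mathcal D$-module generated by the rows of $U$ is thus contained in $\varepsilon^{-c}\mathcal D^r$. Phase 1 leaves this module unchanged. Phase 3 enlarges it strictly, because the rows of $U$ are independent over $\mathcal E$ and $\varepsilon^{-1}\notin\mathcal D$.

The ring $\mathcal D$ is left Noetherian, being a ring of differential operators over the Noetherian ring $k[[\varepsilon]]$. Hence Phase 3 is executed only finitely many times. ∎

### 4.2 A Solution with Independent Parameters

Fix $U$ and $c$ as above, and choose an integer
$$N>\max\{c,\ \operatorname{ord}_\varepsilon G(\hat x)\}.$$
Let $\bar z\in k[\varepsilon]^d$ be the truncation of $\hat z$ modulo $\varepsilon^{2N}$. Let $u=(u_1,\dots,u_d)$ be differential indeterminates over $k$.

**Lemma 4.2.** *There exist a differential ring $S\supseteq k\{u\}$, which is a polynomial ring over $k\{u\}$ in at most countably many variables, and a point $\tilde x=(\tilde z,\tilde y)\in S[[\varepsilon]]^n$ such that*
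$$\tilde z=\bar z+\varepsilon^{2N}u,\qquad \tilde x\equiv\hat x\pmod{\varepsilon^N},\qquad A(\tilde x)=0.$$

*Proof.* Substitute $z=\hat z+\varepsilon^{2N}\zeta$ and $y=\hat y+\varepsilon^N\chi$. Since $A(\hat x)=0$, Taylor expansion gives
$$A(z,y)=\varepsilon^N\Lambda\chi+\varepsilon^{2N}B(\zeta,\chi),$$
where $B$ is a vector of differential polynomials over $k[[\varepsilon]]$.

Apply $\varepsilon^{-N}U$ to this vector. By (5) and $N>c$, we obtain
$$\varepsilon^{-N}UA(z,y)=(U\Lambda)^\#\chi+\varepsilon\,C(\zeta,\chi), \tag{6}$$
where $C$ is again a vector of differential polynomials over $k[[\varepsilon]]$.

Put $\zeta=u+\varepsilon^{-2N}(\bar z-\hat z)$ and $\chi=\sum_{j\ge0}\chi_j\varepsilon^j$. The right-hand side of (6) vanishes if and only if
$$(U\Lambda)^\#\chi_j=\beta_j\qquad(j=0,1,2,\dots),$$
where $\beta_j$ is a vector of differential polynomials over $k$ in $u,\chi_0,\dots,\chi_{j-1}$.

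The matrix $(U\Lambda)^\#$ is triangular with nonzero diagonal, and it does not contain the parameters $u$. Back substitution therefore reduces these systems to a sequence of scalar equations
$$T^{(h)}+\alpha_{h-1}T^{(h-1)}+\cdots+\alpha_0T=\beta,\qquad \alpha_0,\dots,\alpha_{h-1}\in k,$$
where $\beta$ belongs to the ring constructed so far.

If $h=0$, we set $T=\beta$. Otherwise, we adjoin polynomial variables $T,T',\dots,T^{(h-1)}$ and use the equation to extend the derivation. Let $S$ be the union of the resulting rings.

We have found a point $\tilde x$ with $UA(\tilde x)=0$. The Laurent series over $S$ form an $\mathcal E$-module, and $U$ is invertible over $\mathcal E$. Hence $A(\tilde x)=0$. ∎

### 4.3 Specialization of the Parameters

**Proposition 4.3.** *Let $W_1\subseteq V$ be irreducible of dimension $e<d$, with generic point $\eta$. Suppose that $k$ is differentially algebraic over $K\langle\eta\rangle$ and that $\hat x$ has center $\eta$. Then the conclusion of Theorem 1.1 holds for $W_1$, $V$ and $g$.*

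*Proof.* Let $\mathfrak q$ be a prime differential ideal of $k\{u\}$. Then $S/\mathfrak qS$ is a polynomial ring over $k\{u\}/\mathfrak q$, so it is a differential domain containing $k$. Let $\tilde x_{\mathfrak q}=(\tilde z_{\mathfrak q},\tilde y_{\mathfrak q})$ be the image of $\tilde x$ in $(S/\mathfrak qS)[[\varepsilon]]^n$. The prime differential ideal
$$I_{\mathfrak q}=\{f\in K\{x\}\mid f(\tilde x_{\mathfrak q})=0\}$$
defines an irreducible variety $Z(\mathfrak q)$. These varieties have the following properties.

**(a)** *We have $W_1\subseteq Z(\mathfrak q)\subseteq V$ and $G\notin I_{\mathfrak q}$.* The first inclusion holds because $\tilde x_{\mathfrak q}$ has constant term $\eta$. Moreover, $G(\tilde x_{\mathfrak q})\equiv G(\hat x)\not\equiv0$ modulo $\varepsilon^N$. The second inclusion now follows from Lemma 2.1.

**(b)** *If $\mathfrak q\subseteq\mathfrak q'$, then $I_{\mathfrak q}\subseteq I_{\mathfrak q'}$. If $\mathfrak q=\bigcap_j\mathfrak q_j$, then $I_{\mathfrak q}=\bigcap_jI_{\mathfrak q_j}$.* The first assertion is clear. The second holds because $S$ is free over $k\{u\}$, so that $\mathfrak qS=\bigcap_j\mathfrak q_jS$.

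**(c)** *The dimension of $Z(\mathfrak q)$ is the differential transcendence degree of $\tilde z_{\mathfrak q}$ over $K$.* This follows from Lemma 2.1.

We now choose the ideals. Put
$$\mathfrak p_i=[u_{i+1},\dots,u_d]\quad(0\le i\le d),\qquad \mathfrak p_{i,j}=[u_i^{(j)},u_{i+1},\dots,u_d]\quad(1\le i\le d,\ j\ge0),$$
where $\mathfrak p_d=0$. These ideals are prime, and
$$\mathfrak p_{i-1}=\mathfrak p_{i,0}\supseteq\mathfrak p_{i,1}\supseteq\cdots,\qquad \bigcap_j\mathfrak p_{i,j}=\mathfrak p_i .$$

Let $d_i=\dim Z(\mathfrak p_i)$. We compute dimensions by (c), noting that the constant $\varepsilon$ is differentially algebraic over $K$.

- The tuple $\tilde z_{\mathfrak p_0}=\bar z$ lies in $k[\varepsilon]^d$, so it is differentially algebraic over $K\langle\eta\rangle$. Hence $d_0\le e$, and (a) gives $d_0=e$.
- The tuple $\tilde z_{\mathfrak p_d}=\bar z+\varepsilon^{2N}u$ is differentially independent over $k(\varepsilon)$. Hence $d_d=d$.
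- View $k\{u_1,\dots,u_{i-1}\}$ as a subring of $k\{u_1,\dots,u_i\}$. Then $\tilde z_{\mathfrak p_{i-1}}$ and $\tilde z_{\mathfrak p_i}$ differ only in the $i$th coordinate. Together with (b), this gives $d_{i-1}\le d_i\le d_{i-1}+1$.
- Similarly, $\tilde z_{\mathfrak p_{i,j}}$ is obtained from $\tilde z_{\mathfrak p_{i-1}}$ by adding, in the $i$th coordinate, an element whose $j$th derivative is zero. This element is differentially algebraic over $K$. Hence $\dim Z(\mathfrak p_{i,j})=d_{i-1}$ for all $j$.

For each $s$ with $e\le s<d$, there is therefore a unique $i$ with $d_{i-1}=s$ and $d_i=s+1$. For this $i$, the varieties
$$Z(\mathfrak p_{i,0})\subseteq Z(\mathfrak p_{i,1})\subseteq\cdots$$
all have dimension $s$.

This sequence is not eventually constant. Otherwise, (b) would give $Z(\mathfrak p_i)=Z(\mathfrak p_{i,j})$ for large $j$, although the dimensions differ. Let $Z_{s,0}\subsetneq Z_{s,1}\subsetneq\cdots$ be a strictly increasing subsequence.

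By (b), the sequences for different $s$ are nested in increasing order of $s$. By (a), all their members contain $W_1$, lie in $V$, and are not contained in $\{g=0\}$. They are proper subvarieties of $V$ because $s<d$. ∎

## 5 Proof of the Main Theorem

We prove Theorem 1.1 by Noetherian induction on $V$. Assume that it holds for all proper irreducible subvarieties of $V$. Take a characteristic set of $I(V)$, and put $G=gH$.

Every differential field $L$ has a differentially closed extension that is differentially algebraic over $L$, namely its differential closure. By Proposition 4.3, it therefore suffices to find an irreducible variety $W_1$ with the following properties.

1. We have $W\subseteq W_1\subseteq V$ and $\dim W_1=e$.
2. The generic point $\eta$ of $W_1$ is the center of an arc over the differential closure of $K\langle\eta\rangle$ that lies on $V$ and satisfies $G\neq0$.

If $G\notin I(W)$, we take $W_1=W$ and the constant arc $\hat x=\eta$.

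Suppose that $G\in I(W)$. Then $W$ is contained in an irreducible component $Y$ of $V\cap\{G=0\}$, and $Y\subsetneq V$. Take $h\notin I(Y)$ from Proposition 3.1.

If $\dim Y=e$, put $W_1=Y$. If $\dim Y>e$, apply the induction hypothesis to $W\subseteq Y$ and $h$, and let $W_1$ be the first member $Z_{e,0}$ of the resulting chain.

In both cases, $W\subseteq W_1\subseteq Y$, $\dim W_1=e$ and $h\notin I(W_1)$. The generic point of $W_1$ is thus a point of $Y$ at which $h\ne0$, and Proposition 3.1 provides the required arc. This completes the proof. ∎

## 6 Examples

### 6.1 Ritt's Variety

Let $K=\mathbb Q(t)$ with $t'=1$, and let $V$ be the general solution of (1). Put $w=x_2/x_1$. Away from the singular solutions, equation (1) is equivalent to
$$x_1=\frac{x_3\,(w')^2}{w^5-1},\qquad x_2=w\,x_1 .$$
The choice $w=t$ and $x_3=\varepsilon$ gives an arc centered at the origin along which the initial and the separant are nonzero.

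A long gap chain can be written down directly. Let $Z_{0,j}$ be the locus of the point obtained by taking $w=t$ and a generic solution of $x_3^{(j)}=0$. Let $Z_{1,j}$ be the locus obtained by taking a generic $x_3$ and a generic solution of $w^{(j+2)}=0$. Then
$$\{0\}=Z_{0,0}\subsetneq Z_{0,1}\subsetneq\cdots\subsetneq Z_{1,0}\subsetneq Z_{1,1}\subsetneq\cdots\subsetneq V .$$

### 6.2 A System with Cancellation

Let $V$ be the closure of the set of solutions with $z\ne0$ of
$$A_1=zy_1'+y_1+y_2=0,\qquad A_2=zy_2'+y_1+y_2=0 .$$
Along the arc $(\hat z,\hat y_1,\hat y_2)=(\varepsilon,0,0)$, we have
$$\Lambda=\begin{pmatrix}\varepsilon\partial+1&1\\1&\varepsilon\partial+1\end{pmatrix},\qquad \Lambda^\#=\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
The tight coefficient matrix is singular. Phase 1 subtracts the first row from the second, and Phase 3 turns the second row into $(-\partial,\partial)$. The next Phase 1 adds $\partial$ times the first row to the second. The procedure then stops with
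$$U\Lambda=\begin{pmatrix}\varepsilon\partial+1&1\\\varepsilon\partial^2&2\partial\end{pmatrix},\qquad (U\Lambda)^\#=\begin{pmatrix}1&1\\0&2\partial\end{pmatrix}.$$

This example also shows why Section 5 needs an induction. Let $g=y_1+y_2$, so that $zg'=-2g$ on $V$. Along an arc centered at the origin, $z$ has positive order in $\varepsilon$, which forces $g=0$. Thus no single arc leads from the origin into the open set $\{g\ne0\}$.

Two steps do suffice. The origin lies in the closure of the points $(z,0,0)$ with $z$ a nonzero constant. Each of these points is the center of the arc with $y_1=y_2=\varepsilon\exp(-2t/z)$, along which $g\ne0$.

## 7 Conclusion

We have proved Kolchin's catenary conjecture for ordinary differential equations in characteristic zero, at all points and for arbitrary irreducible starting subvarieties. The proof constructs arcs at the components of the singular locus and makes the equations tight along these arcs by row operations that do not involve the parameters. A single formal solution then yields the whole chain by specialization.

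We have not settled the case of several commuting derivations. There one would need a substitute for Theorem 2.2, and a version of Lemma 4.2 that accounts for integrability conditions.
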